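\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[thm]{Remark}
\newenvironment{rem}{\begin{rema}}{\hfill$\triangle$\end{rema}}
\numberwithin{equation}{section}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\SD}{\operatorname{SD}}
\newcommand{\Pd}{\mathbb P^2}
\newcommand{\Ol}{\mathcal O}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathfrak M}
\newcommand{\E}{\mathcal E}
\newcommand{\Hc}{\mathcal H}
\newcommand{\K}{\mathcal K}
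\newcommand{\Sc}{\mathcal S}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Zc}{\mathcal Z}

\title{Strange duality on the projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14D20, 14J60, 14F08, 16G20}
\keywords{Strange duality, moduli of sheaves, quivers with relations, stability conditions}

\begin{document}

\begin{abstract}
Le Potier conjectured that the spaces of theta functions on two moduli spaces of semistable sheaves on $\Pd$ with orthogonal Chern characters are dual to each other. We prove this, in all ranks, when both discriminants exceed $3$, and more generally when they satisfy an explicit inequality. If one of the classes is one-dimensional, it is enough that the other has discriminant greater than $1$. The proof rests on the Grothendieck trace of a derived Quot scheme.
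\end{abstract}

\maketitle
{\small\setcounter{tocdepth}{1}\tableofcontents}

\section{Introduction}

Semistable sheaves on the projective plane can be described by monads. In the hands of Dr\'ezet and Le Potier \cite{DLP} this description led to the classification of their Chern characters. It also exhibits the moduli space $M(c)$ of semistable sheaves of class $c$ as a moduli space of representations of the Beilinson quiver with its commutativity relations. Other birational models of $M(c)$ are obtained by varying a Bridgeland stability condition \cite{ABCH,LZ}.

After constructing a moduli space one wants to know the sections of its line bundles. For an acyclic quiver without relations there is a complete answer. Given two dimension vectors that are orthogonal for the Euler form, the determinant of the complex computing $\Hom$ and $\Ext^1$ is a semi-invariant of each of the two representations, and it puts the two spaces of semi-invariants in duality \cite{DW,DSW}. The analogue for vector bundles on a curve is the strange duality theorem of Belkale \cite{Bel} and Marian and Oprea \cite{MO}. Both results concern hereditary categories. Relations create higher Ext groups; for instance, the long exact sequence of Gothen and King for twisted quiver sheaves \cite{GK} has to be replaced by the spectral sequence of Bartocci, Bruzzo and Rava \cite{BBR}.

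Le Potier conjectured that on $\Pd$ the duality survives nevertheless (see \cite{Dan}). If $\chi(c\cdot d)=0$, the pairs of sheaves $(E,G)$ with $H^0(E\otimes G)\neq0$ define a map
\[
\SD\colon H^0(M(c),\Theta_d)^*\longrightarrow H^0(M(d),\Theta_c),
\]
and the conjecture says that it is an isomorphism. As far as we know, it has been proved only for special families of classes. Danila \cite{Dan} and Abe \cite{Abe1} treated rank two sheaves against curves of small degree, and Abe \cite{Abe2} treated moduli spaces of height zero. For sheaves of rank $r$ with $c_1=0$ and $c_2=n$ against curves of degree $k$, Yuan \cite{Yuan} showed by quiver methods that the map is always injective, and that it is bijective if $n\in\{r,r+1\}$ or $k\le3$. When one class has rank one, finite Quot schemes were used in \cite{BGJ}, and Goller and Lin \cite{GL} obtained injectivity if the other class is sufficiently positive.

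In this paper we prove the conjecture for all ranks and slopes, provided the discriminants are not too small (Theorem \ref{main}). The theorem covers all pairs with $\Delta(c),\Delta(d)>3$, and all pairs with $d$ of rank zero and $\Delta(c)>1$. In particular it settles the family studied by Danila, Abe and Yuan for all $n\geq r$ and all $k$.

The idea is as follows. Write $F=E^\vee$ for the derived dual and $W=G$, and let $\theta(F,W)$ be the determinant of $\RHom(F,W)$. Suppose that an object $V$ has finitely many presentations $F_i\to V\to W_i$, all transverse. For theta functions $\xi$ and $\eta$ on the two moduli spaces, consider
\begin{equation}\label{naive}
\sum_i\frac{\xi(F_i)\,\eta(W_i)}{\theta(F_i,W_i)} .
\end{equation}
The denominator is the Jacobian of the map from the Quot scheme to the moduli of $V$. So \eqref{naive} is a Grothendieck trace, and it is a regular function of $V$, hence a constant. Take $\eta=\theta(F',-)$ and evaluate the constant at an object $V$ containing $F'$. Only one term survives, and it equals $\xi(F')$. This forces $\theta$ to be nondegenerate.

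The use of Quot schemes in this problem is due to Marian and Oprea \cite{MO}, and the determinant appears as a ramification divisor in \cite{BKR}. The method of \cite{MO} needs the Quot scheme to be finite and reduced, and compares its length with a Verlinde number. We need neither fact, because the trace is defined on the derived Quot scheme. On the other hand, the $F_i$ and $W_i$ may be unstable and obstructed, so $\xi$ and $\eta$ must be extended to them.

In Section \ref{theta} we state the theorem, and in Section \ref{stab} we collect the facts on stability conditions and duality that we use. In Section \ref{ineq} we choose a stability condition adapted to the pair $(c,d)$ and prove an inequality for the Euler form. This inequality is the hypothesis of the extension result of Section \ref{ext}, which is a form of the quantization theorem of Teleman and Halpern-Leistner \cite{Tel,HL}. Section \ref{change} compares the resulting moduli stacks with the Gieseker moduli spaces. The trace is studied in Section \ref{trace}, where the proof is completed. Section \ref{example} is devoted to an example.

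We do not treat the pairs excluded by Theorem \ref{main}, among which are those with a discriminant at most $1$. For them, two walls that we need to intersect are disjoint in the upper half-plane.

\section{Theta line bundles}\label{theta}

We work over $\mathbb C$ and identify a class $x\in K=K_0(\Pd)$ with its Chern character $(r,c_1,\ch_2)$. We set $\delta(x)=c_1^2-2r\ch_2$ and, if $r\ne0$, $\mu=c_1/r$ and $\Delta=\delta/2r^2$. For classes of nonzero rank the Euler form is
\[
\chi(x,x')=rr'\big(P(\mu'-\mu)-\Delta-\Delta'\big),\qquad P(y)=\tfrac12(y+1)(y+2).
\]
For all classes one has
\begin{equation}\label{euler}
\chi(x,x)=r^2-\delta(x),\quad \chi(x,x')-\chi(x',x)=3(rc_1'-r'c_1),\quad \chi(x,x')=\chi(x',x(-3)).
\end{equation}
The real classes with $\delta=0$ are the multiples of the class $\mathrm{pt}$ of a point and of the classes $o(y)=(1,y,y^2/2)$, $y\in\mathbb R$.

Let $c$ and $d$ be classes of Gieseker-semistable sheaves, with $r(c)>0$ and $\chi(c\cdot d)=0$. We assume either that $r(d)>0$ and $\nu=\mu(c)+\mu(d)\geq0$, or that $d$ is a class of pure one-dimensional sheaves. The moduli spaces $M(c)$ and $M(d)$ are projective and irreducible \cite{DLP,LP}. For semistable $E$ and $G$ of these classes the higher Tor sheaves and $H^2(E\otimes G)$ vanish. So in families $\mathrm R\Gamma(E\otimes G)$ is locally a map between two vector bundles of the same rank. Its determinant is a section $\theta$ of $\det \mathrm R\Gamma(E\otimes G)^{-1}$. This line bundle descends to a product $\Theta_d\boxtimes\Theta_c$ on $M(c)\times M(d)$ (see \cite{Dan}), and $\theta$ is the same thing as the map $\SD$ of the Introduction.

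\begin{thm}\label{main}
Suppose that one of the following conditions holds:
\begin{itemize}
\item[(S1)] $r(d)>0$ and $(2\Delta(c)-1)(2\Delta(d)-1)>(\nu+3)^2$;
\item[(S2)] $r(d)=0$ and $\Delta(c)>1$.
\end{itemize}
Then $\SD\colon H^0(M(c),\Theta_d)^*\to H^0(M(d),\Theta_c)$ is an isomorphism. In particular, $H^0(M(c),\Theta_d)$ is spanned by the sections $\theta(-,G)$ with $G\in M(d)$.
\end{thm}

\begin{rem}\label{range}
If $r(d)>0$, set
\[
u_c=\frac{2\Delta(c)-1}{\nu+3},\qquad u_d=\frac{2\Delta(d)-1}{\nu+3}.
\]
Orthogonality means $P(\nu)=\Delta(c)+\Delta(d)$, that is, $u_c+u_d=\nu$. Condition (S1) says that $u_cu_d>1$, and then both numbers are positive. Since $2\Delta(c)-1=u_c^2+3u_c+u_cu_d$, and symmetrically for $d$, condition (S1) holds whenever both discriminants exceed $3$. For fixed $\Delta(c)>1$ it holds as soon as $\Delta(d)$ is large enough.
\end{rem}

\section{Stability conditions and Ext groups}\label{stab}

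For $s\in\mathbb R$ and $h>0$ let $\sigma_{s,h}$ be the Bridgeland stability condition on $D^b(\Pd)$ whose heart is the tilt $\Coh^s$ of $\Coh(\Pd)$ at the slope $s$, and whose central charge is
\[
Z_{s,h}=-\ch_2^s+\tfrac12h^2r+ih\ch_1^s,\qquad \ch^s=e^{-sH}\ch .
\]
The kernel of $Z_{s,h}$ is spanned by $e_{s,h}=o(s)+\frac12h^2\,\mathrm{pt}$, and $\delta(e_{s,h})=-h^2$. We abbreviate Harder--Narasimhan to HN, and write $\phi^+$ and $\phi^-$ for the largest and smallest HN phases. The following facts are standard; see \cite{ABCH,MS} for the first two, \cite{Mar} for the third, and \cite{AP,Tod,TV} and \cite[\S11]{BL} for the last.

\begin{itemize}
\item[(B1)] Semistable objects satisfy $\delta\geq0$. Only finitely many classes in $K$ have $\delta\ge0$ and bounded $Z_{s,h}$, locally uniformly in $(s,h)$.
\item[(B2)] Let $w$ be the class of a semistable sheaf with $\delta(w)>0$, and put $\mu(w)=+\infty$ if $r(w)=0$. In the region $s<\mu(w)$, the loci $\{e_{s,h}\in\Pi\}$, for planes $\Pi\subset K_{\mathbb R}$ through $w$, are nested semicircles. Their endpoints $y_1<y_2<\mu(w)$ satisfy $o(y_j)\in\Pi$. The walls for $w$ form a locally finite set of such semicircles. Outside a large enough semicircle, the semistable objects of class $w$ in $\Coh^s$ are the Gieseker-semistable sheaves.
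\item[(B3)] The functor $X\mapsto X^\vee[1]$ identifies the $\sigma_{s,h}$-semistable and the $\sigma_{-s,h}$-semistable objects with phase in $(0,1)$.
\item[(B4)] Let $\sigma$ be a $\widetilde{GL}{}_2^+(\mathbb R)$-translate of some $\sigma_{s,h}$, with rational central charge and heart $\A$. The objects of $\A$ of class $x$ form an open substack $\M_\A(x)$ of the derived stack of perfect complexes. Those whose HN factors have prescribed classes form a bounded family, and the HN polygon is upper semicontinuous. Relative Quot spaces in $\A$ exist and satisfy the valuative criterion for properness.
\end{itemize}
We denote by $\M_\sigma(x)\subset\M_\A(x)$ the open substack of semistable objects. A phase is called \emph{punctual} if it is the phase of a shift of a skyscraper sheaf. Statements like the next one go back to Li and Zhao \cite{LZ}.

\begin{lemma}\label{twist}
Let $\sigma$ and $\A$ be as in {\rm(B4)}.
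\begin{itemize}
\item[a)] If $X,Y\in\A$, then $\Ext^j(X,Y)=0$ for $j\notin[0,2]$.
\item[b)] Let $X$ be semistable, with a phase $\phi$ that is not punctual. Then $\Ext^2(X,Y)=0$ if $\phi^-(Y)\ge\phi$, and $\Ext^2(Y,X)=0$ if $\phi^+(Y)\le\phi$.
\end{itemize}
Part {\rm b)} holds for every $\sigma_{s,h}$, rational or not.
\end{lemma}

\begin{proof}
By Serre duality it suffices to show that $\phi^+(X(-3))\le\phi^+(X)$ for every $X\neq0$, with strict inequality if $\phi^+(X)$ is not punctual. We may take $\sigma=\sigma_{s,h}$. Then $\phi^+(X(-3))$ is the largest phase of $X$ for $\sigma_{s+3,h}$. One computes
\[
\operatorname{Im}\big(\overline{Z_{s,h}}\;\partial_sZ_{s,h}\big)=-\tfrac h2\big(\delta+(\ch_1^s)^2+h^2r^2\big).
\]
By (B1), the phase of the class of a semistable object is therefore strictly decreasing in $s$, unless the class is a multiple of $\mathrm{pt}$, in which case it is constant. The function $s\mapsto\phi^+(X)$ is continuous, and by (B1) it is piecewise the phase of such a class. The claim follows.
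\end{proof}

The tangent complex of $\M_\A(x)$ is $\RHom(X,X)[1]$, so this stack is quasi-smooth by part a). Consider the derived stack of exact sequences $0\to X_1\to X\to X_2\to0$ in $\A$ with given classes. Over $\M_\A(x_1)\times\M_\A(x_2)$ it is the total space of $\RHom(X_2,X_1)[1]$, so it is quasi-smooth too. Over $\M_\A(x_1+x_2)$ it is a derived Quot space, with relative tangent complex $\RHom(X_1,X_2)$.

We use three facts from Grothendieck duality for derived stacks. See \cite[\S2.2]{AG}, \cite[Vol.~I, Ch.~4--5; Vol.~II, Ch.~9, \S\S5, 7]{GR}, and \cite{STV} for determinants.
\begin{itemize}
\item[(D1)] If $g$ is a morphism between quasi-smooth stacks, with cotangent complex $\mathbb L_g$, then $g^!\Ol\simeq\det\mathbb L_g[\rk\mathbb L_g]$.
\item[(D2)] If $g$ is proper and representable, $g^!$ is right adjoint to $g_*$. On complexes bounded below, $g^!$ and the trace $g_*g^!\to\mathrm{id}$ commute with quasi-smooth base change.
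\item[(D3)] Let $i\colon\Sc\to\U$ be a closed immersion of quasi-smooth stacks of finite type with normal complex $N$, and let $L$ be a line bundle on $\U$. Then $\mathrm R\Gamma_\Sc(\U,L)$ has an exhaustive increasing filtration with graded pieces $\mathrm R\Gamma(\Sc,\Sym^nN\otimes i^!L)$, $n\ge0$.
\end{itemize}
We need (D1) on the derived stack and not only on its truncation, so we recall where it comes from. Deformation to the normal bundle filters $g^!\Ol$, and the associated graded object is the relative dualizing complex of the zero section. This is invertible and lies in a single weight, so the filtration has one step. It depends only on $\mathbb L_g$, is multiplicative in exact triangles, and is the shifted determinant for a shifted vector bundle.

\section{An inequality for the Euler form}\label{ineq}

From now on we assume (S1) or (S2), and we write
\[
f=c^\vee,\qquad w=d,\qquad v=f+w,\qquad\text{so that}\quad\chi(f,w)=0.
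\]
In case (S1) put $s_0=u_c-\mu(c)=\mu(d)-u_d$ and $h_0^2=u_cu_d-1$. In case (S2) put $u_c=0$, $s_0=-\mu(c)$ and $h_0^2=2\Delta(c)-2$. In both cases $h_0^2>0$, and substitution in the Euler form gives
\begin{equation}\label{e0}
\chi(f,e_{s_0,h_0})=\chi(e_{s_0,h_0},w)=0 .
\end{equation}

Let $\alpha(y)=\chi(f,o(y))$ and $\beta(y)=\chi(o(y),w)$, and write $R_x=\sqrt{2\Delta(x)+1/4}$. The function $\alpha$ is negative exactly between $\alpha_\pm=-\mu(c)-\frac32\pm R_c$. The function $\beta$ is negative exactly between $\beta_\pm=\mu(d)+\frac32\pm R_d$ in case (S1), and between $\beta_-=s_0$ and $\beta_+=+\infty$ in case (S2). The loci $\chi(f,e_{s,h})=0$ and $\chi(e_{s,h},w)=0$ are the semicircles with endpoints $\alpha_\pm$ and $\beta_\pm$; in case (S2) the second one is a vertical line. We call them the \emph{theta walls}.

By \eqref{e0} the theta walls meet at $(s_0,h_0)$. Hence $\beta_-<\alpha_+$ and $R_c>u_c+\frac32\ge\frac32$. In case (S1) we have likewise $R_d>\frac32$, while $R_c,R_d<\nu+\frac32$ by orthogonality; thus $|R_c-R_d|<\nu$. In both cases it follows that
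\begin{equation}\label{chain}
\alpha_-+3<\beta_-<\alpha_+<\beta_+-3 .
\end{equation}

Let $e$ be the positive multiple of $e_{s_0,h_0}$ with $\chi(e,e)=1$, and put
\[
A=-\chi(f,f),\quad B=-\chi(w,w),\quad m=-\chi(w,f),\quad p=-\chi(e,f),\quad q=-\chi(w,e).
\]
These numbers are computed from \eqref{euler} and \eqref{e0}. In case (S1),
\begin{gather*}
A=r(c)^2u_c(\nu+3),\qquad B=r(d)^2u_d(\nu+3),\qquad m=3r(c)r(d)\nu,\\
p=3r(c)\sqrt{u_c/u_d},\qquad q=3r(d)\sqrt{u_d/u_c}.
\end{gather*}
In case (S2), $A=r(c)^2(2\Delta(c)-1)$, $B=c_1(d)^2$, $m=3r(c)c_1(d)$, $p=0$ and $q=m/\sqrt A$. In both cases $A,B,m,q$ are positive, $p\ge0$, and
\begin{equation}\label{markov}
Aq^2\le m^2+mpq .
\end{equation}
In case (S1), exchanging $c$ and $d$ exchanges $p$ and $q$ and transposes $\SD$. So we may and do assume that $p\le q$.

Every $x\in K_{\mathbb R}$ can be written uniquely as $x=af+te+bw$, and
\[
a=-\chi(f,x)/A,\qquad b=-\chi(x,w)/B .
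\]

\begin{lemma}\label{linear}
If $x\neq0$, $\delta(x)\ge0$ and $a,b\ge0$, then $\chi(x,v)<0$ and $\chi(v,x)<0$.
\end{lemma}

\begin{proof}
The form $\delta$ has signature $(2,1)$ and $\delta(e)<0$. Working in the plane spanned by $x$ and $e$, we can write $x$ as a nonnegative combination of two classes with $\delta=0$ whose coordinates $(a,b)$ are positive multiples of those of $x$. So we may assume $\delta(x)=0$. By \eqref{euler},
\[
\chi(o(y),v)=\alpha(y-3)+\beta(y),\qquad \chi(v,o(y))=\alpha(y)+\beta(y+3).
\]
If $x=o(y)$, then $\alpha(y),\beta(y)\le0$, so $y\in[\beta_-,\alpha_+]$. By \eqref{chain}, $\alpha(y-3)$ and $\beta(y+3)$ are negative. If $x=-o(y)$, then $\alpha(y),\beta(y)\ge0$, so $y\le\alpha_-$ or $y\ge\beta_+$. By \eqref{chain}, $\alpha(y-3)$ and $\beta(y+3)$ are positive. Finally $a(\mathrm{pt})<0$, and for $x=-\mathrm{pt}$ both numbers equal $-r(v)<0$.
\end{proof}

\begin{prop}\label{key}
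There is a rational number $\rho\in(0,1]$ such that the following holds for all $x\ne0$ with $\delta(x)\ge0$ and $a,b\ge0$.
\begin{itemize}
\item[a)] If $\rho a+b\le\rho$ and $x\ne f$, then $\chi(x,v-x)<0$.
\item[b)] If $a\le1$, $\rho a+b\le1$ and $x\ne w$, then $\chi(v-x,x)<0$.
\end{itemize}
\end{prop}

\begin{proof}
For every $x$ one has
\[
\chi(x,v-x)=-Aa(1-a)-Bb(1-b)-m(1-a)b+t\big(qb-p(1-a)\big)-t^2 .
\]
The maximum over $t$ is
\[
\varepsilon(a,b)=-Aa(1-a)-Bb(1-b)-m(1-a)b+\tfrac14\big(qb-p(1-a)\big)^2 .
\]
The form $-\chi(x,x)$ has signature $(2,1)$ and is negative on $e$. So the quadratic part of $\varepsilon$ is positive definite, and $\varepsilon$ is convex. Note that $\varepsilon(1,0)=0$, and that $\chi(x,v-x)=-t^2$ when $(a,b)=(1,0)$.

We find two points where $\varepsilon$ is negative. If $p>0$, then $\varepsilon(0,p/q)<0$; if $p=0$, then $\varepsilon(0,b)<0$ for small $b>0$. So there is a rational $\rho\in(0,1]$ with $\varepsilon(0,\rho)<0$. Next let $\lambda=q^2/(2m+pq)$. By \eqref{markov},
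\[
\frac{\varepsilon(1-\lambda,1)}{\lambda}=A\lambda-A-m+\frac{m^2}{2m+pq}\le-A<0 .
\]
If $\lambda<1$, then $(q-p)^2\le q(q-p)<2m$, so that $\varepsilon(0,1)<0$, and we replace $\lambda$ by $1$. In either case $\lambda\ge1$ and $\varepsilon(1-\lambda,1)<0$.

Let $\Gamma$ be the broken line with vertices $(1,0)$, $(0,\rho)$, $(1-\lambda,1)$. By convexity, every class $x'\neq f$ whose coordinates $(a,b)$ lie on $\Gamma$ satisfies $\chi(x',v-x')<0$.

In the situation of a), there is $\kappa\ge1$ such that $\kappa x$ has its coordinates on the first segment of $\Gamma$. Hence $\chi(x,v)-\kappa\chi(x,x)\le0$, with equality only if $\kappa x=f$. This expression is an affine function of $\kappa$, and it is negative at $\kappa=0$ by Lemma \ref{linear}. So it is negative at $\kappa=1$, unless $x=f$.

In the situation of b), the coordinates of $v-x$ lie in the polygon with vertices $(1,1)$, $(1,0)$, $(0,\rho)$, $(0,1)$. As $\lambda\ge1$, there is $\kappa\geq1$ such that $v-\kappa x$ has its coordinates on $\Gamma$. Hence $\chi(v,x)-\kappa\chi(x,x)\le0$, with equality only if $\kappa x=w$, and we conclude in the same way.
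\end{proof}

We can now choose the stability condition. At $(s_0,h_0)$ one has
\begin{align*}
Z(f)&=r(c)(1+h_0^2)+\big(\tfrac32-ih_0\big)r(c)u_c,\\
Z(w)&=r(d)(1+h_0^2)+\big(\tfrac32+ih_0\big)\big(c_1(d)-s_0r(d)\big),
\end{align*}
and $Z=aZ(f)+bZ(w)$. Take a rational point $(s,h)$ close to $(s_0,h_0)$ that lies on no wall for $f$ or $w$. In case (S1) we take it outside both theta walls. In case (S2) we take it outside the semicircular theta wall, with $s>s_0$. Then $Z_{s,h}(f)$ has phase in $(-\frac12,0)$ and $Z_{s,h}(w)$ has phase in $(0,\frac12)$.

We redefine $a$ and $b$ by $Z_{s,h}=aZ_{s,h}(f)+bZ_{s,h}(w)$. The regions in Proposition \ref{key} are compact. So by (B1) the proposition remains true for classes in $K$, with the new $a$ and $b$, if $(s,h)$ is close enough to $(s_0,h_0)$.

Let $\sigma$ be the translate of $\sigma_{s,h}$ with central charge $a+ib$ for which the two phases above become $0$ and $\frac12$. Neither of them is punctual. We write $\M_\sigma(f)$ and $\M_\sigma(w)$ for the stacks of semistable objects of these classes and phases. They are smooth by Lemma \ref{twist}.

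\section{Extension of sections}\label{ext}

Fix complexes $F_0$ and $W_0$ of classes $f$ and $w$. On any derived stack of complexes $X$ we have the line bundles
\[
\Theta_w=\det\RHom(X,W_0)^{-1},\qquad\Theta_f=\det\RHom(F_0,X)^{-1}.
\]
Up to isomorphism they depend only on $w$ and $f$. Beilinson's resolution of the diagonal filters $\RHom(F,W)$ by tensor products of a complex depending on $F$ with a complex depending on $W$. Taking determinants gives an isomorphism
\begin{equation}\label{box}
\det\RHom(F,W)^{-1}\simeq\Theta_w\boxtimes\Theta_f
\end{equation}
on the product of any two stacks of complexes of classes $f$ and $w$.

Let $L$ be one of $\Theta_w$, $\Theta_f$, $\Ol$. The scalars acting on the first summand of $X_1\oplus X_2$ act on the fibre of $L$ with a weight $\ell(x_1)$, equal respectively to $\chi(x_1,w)$, $-\chi(f,x_1)$, $0$. The following result is a version of the quantization theorem of \cite{Tel,HL}, proved by the same argument. We split off only one HN factor at a time.

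\begin{prop}\label{extension}
Let $\tau$ be a stability condition as in {\rm(B4)}, with heart $\A$. Let $\U\subset\M_\A(x)$ be an open substack of finite type that contains $\M_\tau(x)$ and is defined by a condition on the classes of the HN factors. Suppose that every unstable object of $\U$ satisfies
\begin{equation}\label{window}
\chi(x_1,x_2)+\ell(x_1)<0,\qquad x_1+x_2=x,
\end{equation}
where either $x_1$ is always the class of the first HN factor, or $x_2$ is always the class of the last one. Then the restriction $\mathrm R\Gamma(\U,L)\to\mathrm R\Gamma(\M_\tau(x),L)$ is an isomorphism.
\end{prop}

\begin{proof}
We treat the first alternative; the second is symmetric. Among the finitely many classes of first HN factors of unstable objects of $\U$, choose $x_1$ with maximal phase and, subject to this, with maximal $|Z|$. A subobject of class $x_1$ of an object of $\U$ is then necessarily its first HN factor.

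Let $\Sc$ be the derived stack of sequences $0\to X_1\to X\to X_2\to0$ with $X\in\U$ and $[X_1]=x_1$. The map $i\colon\Sc\to\U$ is proper by (B4), injective on geometric points, and unramified because $\Hom(X_1,X_2)=0$. So it is a closed immersion, with normal complex $N=\RHom(X_1,X_2)[1]$. Its complement satisfies the same hypotheses as $\U$. By induction it is enough to show that $\mathrm R\Gamma_\Sc(\U,L)=0$.

Since $\U$ is defined by a condition on HN classes, $\Sc$ is the whole total space of $C=\RHom(X_2,X_1)[1]$ over an open substack $\Zc\subset\M_\A(x_1)\times\M_\A(x_2)$. Both $N$ and $L|_\Sc$ are pulled back from $\Zc$. By (D1) and (D3), the complex $\mathrm R\Gamma_\Sc(\U,L)$ is filtered by shifts of the complexes
\[
\mathrm R\Gamma\big(\Zc,\ \Sym(C^\vee)\otimes\Sym^nN\otimes\det N\otimes L\big),\qquad n\ge0 .
\]
The scalar automorphisms of $X_1$ act with weight $-1$ on $C^\vee$ and on $N$, and with weight $-\rk N=\chi(x_1,x_2)$ on $\det N$. By \eqref{window}, all weights of the coefficient complex are negative. So its cohomology on $\Zc$ vanishes.
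\end{proof}

\section{Change of stability}\label{change}

\begin{prop}\label{compare}
The stack $\M_\sigma(w)$ is irreducible and has only constant regular functions. It shares a dense open substack with the stack of Gieseker-semistable sheaves of class $d$, and restriction to this substack induces an isomorphism
\[
H^0(\M_\sigma(w),\Theta_f)\simeq H^0(M(d),\Theta_c).
\]
The same holds for $\M_\sigma(f)$ and the derived duals of the semistable sheaves of class $c$, and gives $H^0(\M_\sigma(f),\Theta_w)\simeq H^0(M(c),\Theta_d)$.
\end{prop}

\begin{proof}
Increase $h$ until the Gieseker chamber for $w$ is reached. There the statement is clear, since $M(d)$ is a good moduli space. Finitely many walls are crossed on the way. Let $\tau$ lie on one of them, and let $\tau^+$ and $\tau^-$ be rational points just above and just below $\tau$. By Lemma \ref{twist}, there is no $\Ext^2$ between $\tau$-semistable objects with the phase of $w$. So $\M_\tau(w)$ is smooth. It suffices to show that the open substacks $\M_{\tau^\pm}(w)$ are dense in it, and that restriction to each of them is an isomorphism on the sections of $\Theta_f$ and of $\Ol$.

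The theta wall with endpoints $\alpha_\pm$ is one of the semicircles of (B2), and $(s,h)$ lies outside it. So the endpoints of the wall through $\tau$ satisfy
\[
y_1<\alpha_-,\qquad\alpha_+<y_2<\mu(w).
\]
By (B1), the classes of $\tau$-semistable objects with the phase of $w$ lie in the cone $\mathcal C$ spanned by $-o(y_1)$ and $o(y_2)$. We claim that
\begin{equation}\label{neg}
\chi(x_1,x_2)<0\qquad\text{whenever } w=x_1+x_2\text{ with }x_1,x_2\in\mathcal C\setminus\{0\}.
\end{equation}
By \eqref{chain} and the inequality $\mu(w)+3\le\beta_+$, the function $\beta$ is positive at $y_1$ and $y_1+3$ and negative at $y_2$ and $y_2+3$. This says that $\chi(-,w)$ and $\chi(w,-)$ are negative on $\mathcal C\setminus\{0\}$. Since
\[
\chi(x_1,x_2)=\chi(x_1,w)-\chi(x_1,x_1)=\chi(w,x_2)-\chi(x_2,x_2),
\]
the claim follows unless both classes lie in the connected set $\mathcal C^-=\{x\in\mathcal C:\chi(x,x)<0\}$. On the plane of $\mathcal C$ the form $\chi$ has determinant $1-P(y_2-y_1)P(y_1-y_2)$, which is negative because $y_2-y_1>3$. Two classes $x,x'\in\mathcal C^-$ with $\chi(x,x')=0$ would form a basis with positive Gram determinant. So $\chi$ does not vanish on $\mathcal C^-\times\mathcal C^-$, and is therefore negative there. This proves \eqref{neg}.

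In $\M_\tau(w)$, the objects whose first HN factor for $\tau^\pm$ has class $x_1$ form a locus of codimension at least $-\chi(x_1,x_2)$, where $x_2=w-x_1$. This is positive by \eqref{neg}, which proves density.

For $\tau^+$, the class $x_1$ lies strictly on the side of $-o(y_1)$ with respect to $w$. Hence $r(x_1)c_1(x_2)<r(x_2)c_1(x_1)$. By \eqref{euler} and \eqref{neg}, $\chi(x_1,x_2)\le\chi(x_2,x_1)-3\le-4$. So the complement of $\M_{\tau^+}(w)$ has codimension at least $4$, and sections of any line bundle extend across it.

For $\tau^-$, the class $x_1$ lies on the side of $o(y_2)$. As $\chi(f,w)=0$ and $\alpha(y_2)>0$, we have $\chi(f,x_1)>0$. So \eqref{window} holds for $\Theta_f$ and for $\Ol$, and Proposition \ref{extension} applies to $\U=\M_\tau(w)$.

By (B3), derived duality identifies $\M_\sigma(f)$ with the stack of $\sigma_{-s,h}$-semistable objects of class $c$. In case (S1) the argument above applies with $c$ and $d$ exchanged. In case (S2) the number $-s$ is slightly less than $\mu(c)$, so $(-s,h)$ already lies in the Gieseker chamber.
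\end{proof}

By Lemma \ref{twist}, the complex $\RHom(F,W)$ on $\M_\sigma(f)\times\M_\sigma(w)$ has amplitude $[0,1]$. Its determinant agrees with $\theta$ on a dense open substack, and we denote it by the same letter. Putting
\[
H=H^0(\M_\sigma(f),\Theta_w),\qquad H'=H^0(\M_\sigma(w),\Theta_f),
\]
we may thus regard $\SD$ as the map $H^*\to H'$ defined by $\theta\in H\otimes H'$.

\section{A trace formula}\label{trace}

Let $\rho$ be as in Proposition \ref{key}, and let $\phi_0\in[-\frac14,0)$ be the phase of $1-i\rho$. Let $\A$ be the heart generated by the $\sigma$-semistable objects with phase in $(\phi_0,\phi_0+1]$. It is of the kind considered in (B4), and $\rho a+b\ge0$ on $\A$. We introduce three open substacks:
\begin{itemize}
\item $\V\subset\M_\A(v)$ consists of the objects with all phases in $[0,\frac12]$;
\item $\X\subset\M_\A(f)$ consists of the objects with $\phi^+\le\frac12$;
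\item $\X'\subset\M_\A(w)$ consists of the objects with $\phi^-\ge0$ all of whose quotients satisfy $a\le1$.
\end{itemize}
Each is defined by a bound on the HN polygon. In each case the phases lie in an interval of length less than $1$, so these stacks are of finite type.

\begin{lemma}\label{extend}
The restrictions $H^0(\X,\Theta_w)\to H$ and $H^0(\X',\Theta_f)\to H'$ are isomorphisms.
\end{lemma}

\begin{proof}
Let $x_1$ be the class of the first HN factor of an unstable object of $\X$. Its phase is in $(0,\frac12]$, and it is the class of a subobject in $\A$. So $a\ge0$, $b>0$ and $\rho a+b\le\rho$. Part a) of Proposition \ref{key} gives $\chi(x_1,f-x_1)+\chi(x_1,w)<0$, which is \eqref{window} for $\Theta_w$.

Let $x_2$ be the class of the last HN factor of an unstable object of $\X'$. Then $0<a\le1$, $b\ge0$ and $\rho a+b\le1$. Part b) gives $\chi(w-x_2,x_2)+\chi(f,x_2)<0$. Since $\ell(w-x_2)=\chi(f,x_2)$, this is \eqref{window} for $\Theta_f$. Now apply Proposition \ref{extension}.
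\end{proof}

Let $\E$ be the derived stack of exact sequences
\[
0\longrightarrow F\longrightarrow V\longrightarrow W\longrightarrow0
\]
in $\A$ with $[F]=f$ and $V\in\V$. Every subobject of $V$ has its phases in $(\phi_0,\frac12]$, and hence satisfies $a\ge0$. It follows that $F\in\X$ and $W\in\X'$. In particular $\E$ is of finite type, and the projection $\pi\colon\E\to\V$ is proper by (B4). Its tangent complex is $\RHom(F,W)$, which has rank zero. By (D1) and \eqref{box},
\begin{equation}\label{omega}
\pi^!\Ol_\V\simeq(\Theta_w\boxtimes\Theta_f)|_\E .
\end{equation}
We fix such an isomorphism. By Lemma \ref{extend}, any $\xi\in H$ and $\eta\in H'$ give a section $\xi\eta$ of $\pi^!\Ol_\V$, and so a function $\Tr_\pi(\xi\eta)$ on $\V$. The direct sum maps $\M_\sigma(f)\times\M_\sigma(w)$ to $\V$. By Proposition \ref{compare}, the source is nonempty and has only constant functions. Therefore
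\begin{equation}\label{T}
T(\xi,\eta)=\Tr_\pi(\xi\eta)(F'\oplus W')
\end{equation}
does not depend on the semistable objects $F'$ and $W'$, and defines a bilinear form on $H\times H'$.

\begin{prop}\label{residue}
Let $F'\in\M_\sigma(f)$ and $W'\in\M_\sigma(w)$ be closed points or, more generally, $\mathbb C$-points.
\begin{itemize}
\item[a)] If $\xi\in H$ and $\xi(F')\ne0$, then $T(\xi,\theta(F',-))\ne0$.
\item[b)] If $\eta\in H'$ and $\eta(W')\ne0$, then $T(\theta(-,W'),\eta)\ne0$.
\end{itemize}
\end{prop}

\begin{proof}
We prove a). The first step is to write $\theta(F',-)$ as the image of a trace map. By Lemma \ref{twist}, the complex $C=\RHom(F',W)$ on $\X'$ has amplitude $[0,1]$, and its rank is zero. We identify $\det C^{-1}$ with $\Theta_f$. Let $\K\to\X'$ be the total space of $C$, which classifies maps $F'\to W$, and let $z$ be its zero section. The relative dualizing complex of $\K$ over $\X'$ is $\Theta_f$. Since $z$ is a section, $z^!\Theta_f\simeq\Ol$, and the trace of $z$ is a morphism
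\[
\gamma_0\colon z_*\Ol_{\X'}\longrightarrow\Theta_f|_\K .
\]
The scalar automorphisms of $W$ act with weight one on $C$ and trivially on $\Theta_f$. Hence $H^0(\K,\Theta_f)=H^0(\X',\Theta_f)$, and $\gamma_0(1)$ is the pullback of a section $\eta_0$ on $\X'$.

Over $\M_\sigma(w)$, write $C$ locally as a square matrix $D$, and let $u$ be the column of coordinates on its source. Then $\Ol_\K$ is the Koszul complex of $Du$, the sheaf $z_*\Ol$ is the Koszul complex of $u$, and the restriction map between them is $\bigwedge^\bullet D$. The morphism $\gamma_0$ is its dual, so that $\gamma_0(1)=\det D$. Thus $\eta_0$ is the extension of $\theta(F',-)$ provided by Lemma \ref{extend}, up to a nonzero scalar.

Next let $\Hc$ be the stack of pairs $(V,\varphi)$, with $V\in\V$ and $\varphi\colon F'\to V$ injective in $\A$. It is open in the total space of $\RHom(F',V)$, which has amplitude $[0,1]$ by Lemma \ref{twist}. So $g\colon\Hc\to\V$ is quasi-smooth. Put $\Y=\E\times_\V\Hc$, with projection $\pi'\colon\Y\to\Hc$. By (D2) and \eqref{omega},
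\[
\pi'^!\Ol\simeq(\Theta_w\boxtimes\Theta_f)|_\Y,\qquad g^*\Tr_\pi(\xi\eta_0)=\Tr_{\pi'}(\xi\eta_0).
\]
The composition $F'\to V\to W$ defines a morphism $k\colon\Y\to\K$. A null-homotopy of this composition is a lift $F'\to F$ of $\varphi$. Such a lift is an injection between objects of $\A$ of the same class, hence an isomorphism. Therefore the base change of $z$ along $k$ is the section $\iota\colon\Hc\to\Y$ of $\pi'$ given by $F=F'$. Pulling back $\gamma_0$ we obtain
\[
\gamma\colon\iota_*\Ol_\Hc\longrightarrow\Theta_f|_\Y,\qquad\gamma(1)=\eta_0 .
\]

The morphism $k$ is quasi-smooth near the image of $\iota$. Indeed, a point of $\Y$ over a point of $\K$ is given by $F\in\X$, an extension of $W$ by $F$, and a lift of $F'\to W$ to $V$. The first two choices are quasi-smooth. The third has tangent complex $\RHom(F',F)$, which has amplitude $[0,1]$ near $F=F'$ by Lemma \ref{twist}. So by (D2) the adjoint $\Ol_\Hc\to\iota^!\Theta_f$ of $\gamma$ is an isomorphism.

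It follows that the adjoint of $\xi\gamma\colon\iota_*\Ol_\Hc\to\pi'^!\Ol$ is $\iota^*\xi=\xi(F')$ times an isomorphism. Since $\pi'\circ\iota$ is the identity and traces are compatible with composition, this adjoint is the function $\Tr_{\pi'}(\xi\eta_0)$ on $\Hc$. So this function vanishes nowhere. Evaluating it at the inclusion $F'\to F'\oplus W'$ and using \eqref{T}, we obtain a).

Part b) is the same argument with the arrows reversed. One uses the complex $\RHom(F,W')$ on $\X$ and the stack of surjections $V\to W'$. The groups $\Ext^2(F,W')$, $\Ext^2(V,W')$ and $\Ext^2(W',W')$ vanish by Lemma \ref{twist}, because the first arguments have $\phi^+\le\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $I\subset H'$ be the image of $\SD$. It contains all the sections $\theta(F',-)$. A nonzero $\xi\in H$ is nonzero at some point $F'$, because $\M_\sigma(f)$ is reduced. By part a) of Proposition \ref{residue}, the linear map
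\[
H\longrightarrow I^*,\qquad\xi\longmapsto T(\xi,-)|_I
\]
is injective. So the rank of $\SD$ is at least $\dim H$. In the same way, part b) shows that the transpose of $\SD$ has rank at least $\dim H'$. Hence $\SD$ is an isomorphism. Its transpose is then surjective, which is the last assertion of the theorem.
\end{proof}

\section{An example: sheaves with trivial determinant}\label{example}

We consider the classes $c=(r,0,-n)$ and $d=(0,k,-\frac32k)$. Thus $M(c)$ parametrizes sheaves of rank $r$ with $c_1=0$ and $c_2=n$, and $M(d)$ parametrizes sheaves with $\chi=0$ on curves of degree $k$. The line bundle $\Theta_d$ is the $k$-th power of the Donaldson determinant line bundle.

\begin{cor}
For all $n\ge r\ge1$ and $k\ge1$, the map $\SD$ for these classes is an isomorphism.
\end{cor}

\begin{proof}
One has $\Delta(c)=n/r$. If $n>r$, condition (S2) holds. The case $n=r$ is proved in \cite{Yuan}.
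\end{proof}

\begin{rem}
The case $r=k=1$, $n\geq2$, shows why Section \ref{ext} is needed. Both spaces of sections have dimension $\binom{n+2}2$. The class $v$ is that of $V=\mathcal I_{Y}(1)$, where $Y$ consists of $n+2$ general points. Each of the $\binom{n+2}{2}$ lines $L$ through two of these points gives a quotient $V\to\Ol_L(-1)$. Its kernel is the ideal sheaf of the set $Y'$ of the remaining points. This is not the derived dual of an ideal sheaf, and it is destabilized for $\sigma$ by $\Ol_{Y'}[-1]$. So in the sum \eqref{naive} over these quotients, the section $\xi$ is evaluated only at unstable objects.
\end{rem}

\end{document}
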